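\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}
\title{Finite extensions and groups without $\cZ$-boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Guilbault and Moran proved that admitting a coarse $\cZ$-boundary is a quasi-isometry invariant. They asked whether the same holds for admitting a geometric action on an absolute retract, which would remove the word ``coarse'' from their theorem. We show that this fails, already for an extension of index two. So does quasi-isometry invariance for weak $\cZ$-structures. We also show that the Bestvina--Brady group of the dunce hat has no coarse $\cZ$-boundary. This gives a negative answer to Bestvina's question whether every group of Type F has a $\cZ$-structure. Finally, we give a virtually CAT(0) group that is not CAT(0).
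\end{abstract}
\maketitle

By the main theorem of Guilbault and Moran \cite{GM}, quasi-isometric groups have the same coarse $\cZ$-boundaries. Such a boundary is a $\cZ$-boundary in the classical sense as soon as the group acts geometrically on an absolute retract (AR). This suggests two stronger statements, which appear in the first two open questions of \cite{GM}. The existence of a geometric action on an AR might itself be a quasi-isometry invariant, or every group with such an action might have a boundary. We disprove both.

\begin{theorem}\label{A}
For each prime $p$ there is a group $N$ of Type F, with an automorphism of order $p$, such that $N\rtimes\Z/p$ admits no proper cocompact action on any AR, of finite or infinite dimension. Moreover, $N$ can be chosen to admit a weak $\cZ$-structure. Hence Type $F^*$, Type $F^*_{AR}$, and the existence of a weak $\cZ$-structure are not invariants of quasi-isometry, or even of commensurability.
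\end{theorem}

\begin{theorem}\label{B}
There is a group $H$, with a finite $2$-dimensional $K(H,1)$, that admits no coarse $\cZ$-boundary. Hence no group quasi-isometric to $H$ admits a $\cZ$-, $E\cZ$-, or coarse $\cZ$-boundary.
\end{theorem}

The finite extension problem for CAT(0) groups, which is part of the motivation in \cite{GM}, also has a negative answer.

\begin{theorem}\label{C}
There is a group that is not CAT(0) but has a CAT(0) subgroup of index two.
\end{theorem}

We do not decide whether admitting a classical $\cZ$-boundary is a quasi-isometry invariant, because we do not know whether $N$ has one.

\section{Introduction}

We use the terminology of \cite{GM}. All ARs are locally compact, separable and metrizable. A \emph{$\cZ$-compactification} of an AR $X$ is a compactification $\overline X=X\sqcup Z$ for which there is a homotopy $h_s\colon\overline X\to\overline X$ with $h_0=\mathrm{id}$ and $h_s(\overline X)\subseteq X$ for $s>0$. Then $\overline X$ is an AR, and we fix a metric $\overline d$ on it. Given a proper metric $d$ on $X$, the compactification is \emph{controlled} if sets of bounded $d$-diameter become $\overline d$-small as they leave every compact subset of $X$. A group has
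\begin{itemize}
\item a \emph{weak $\cZ$-structure} if it acts geometrically on an AR that has a $\cZ$-compactification;
\item a \emph{$\cZ$-structure} if the compactification can be taken to be controlled; and
\item an \emph{$E\cZ$-structure} if, in addition, the action extends to $\overline X$.
\end{itemize}
For a \emph{coarse $\cZ$-structure}, the group need only be coarsely equivalent to a proper metric AR that has a cocompact isometry group and a controlled $\cZ$-compactification. In each case $Z$ is called the boundary.

A group has \emph{Type F} if it has a finite classifying space. It has \emph{Type $F^*$} if it acts properly, cocompactly and rigidly on a contractible CW complex, and \emph{Type $F^*_{AR}$} if it acts properly and cocompactly on an AR. Each of these conditions implies the next.

Bestvina \cite{Bes} asked whether every Type F group has a $\cZ$-structure, and Farrell and Lafont \cite{FL} asked the same for $E\cZ$-structures. Positive answers are known for hyperbolic, CAT(0), systolic and many other groups; see \cite[\S6]{GM19}. Guilbault \cite{Gui} proved that $N\times\Z$ has a weak $\cZ$-structure whenever $N$ has Type F. Theorem~\ref{B} answers both questions, and every part of \cite[Question 1]{GM}.

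Theorem~\ref{A} answers the first two parts of \cite[Question 2]{GM}. The case of Type $F^*$ was recently recorded as open in \cite{DZ}, as was the CAT(0) problem in \cite{AHV}. The closest earlier work is that of Leary and Nucinkis \cite{LN}. By letting finite groups act on the groups of Bestvina and Brady \cite{BB}, they found finite extensions of Type F groups with no cocompact \emph{universal} proper space. Those extensions still act properly and cocompactly on contractible level sets. We take from them the idea of producing a badly behaved centralizer from a badly behaved fixed set in a flag complex. To exclude all actions, we use an infinite periodic flag complex and then arrange unbounded $p$-torsion in the homology of the centralizer.

Sections~\ref{S2} and \ref{S3} prove Theorem~\ref{A}. Section~\ref{S4} gives a restriction on $\cZ$-compactifications of $2$-complexes, which is used in Section~\ref{S5} to prove Theorem~\ref{B}. Section~\ref{S6} proves Theorem~\ref{C}. The three arguments are independent. We end with the questions that remain.

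\section{An obstruction to geometric actions}\label{S2}

Let $P=\Z/p$, and write $\Z/p^\infty=\Z[1/p]/\Z$. In this section cohomology is \v Cech cohomology, and $H_P^*$ is Borel equivariant cohomology with coefficients in $\F_p$. We use the localization theorem of Smith theory \cite[Theorem 4.2]{Qui}: if $Y$ is a compact Hausdorff $P$-space or a finite-dimensional $P$-CW complex, then the restriction
\[
H_P^*(Y)\longrightarrow H_P^*(Y^P)=H^*(Y^P;\F_p)\otimes H^*(P;\F_p)
\]
becomes an isomorphism after inverting a generator of $H^2(P;\F_p)$. The compact case needs no hypothesis on dimension.

\begin{proposition}\label{obstruction}
Let $P$ act on a Type F group $N$, with fixed subgroup $W$. If $G=N\rtimes P$ acts properly and cocompactly on an AR $X$, then no $H_n(W;\Z)$ contains a copy of $\Z/p^\infty$.
\end{proposition}

\begin{proof}
Since $G$ has finite virtual cohomological dimension, Serre's construction \cite[VIII.11]{Bro} gives a finite-dimensional proper $G$-CW complex $E$ in which every finite subgroup has a contractible fixed set.

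There is a $G$-map $X\to E$. To see this, choose a compactly supported continuous $u\geq0$ on $X$ with $\sum_g u(g^{-1}x)=1$ for all $x$. These numbers are the coordinates of a $G$-map to the simplex spanned by $G$. The barycentric subdivision of that simplex is a proper $G$-CW complex, so it maps equivariantly to $E$.

Dividing by the torsion-free group $N$ gives a $P$-map
\[
q\colon M=N\backslash X\longrightarrow B=N\backslash E.
\]
Here $M$ is a compact ANR, both spaces are aspherical, and $q$ is an isomorphism on $\pi_1$. So $q$ is a homotopy equivalence and induces an isomorphism on $H_P^*$. By localization, $H^*(B^P;\F_p)\to H^*(M^P;\F_p)$ is an isomorphism.

The preimage of $B^P$ in $E$ is the disjoint union of the contractible subcomplexes $E^{P'}$, where $P'$ ranges over the subgroups of order $p$. The stabilizer of $E^P$ in $N$ is $W$. Thus $B_0=W\backslash E^P$ is a component of $B^P$ and is a $K(W,1)$. Its preimage $M_0$ in $M^P$ is open and compact, so
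\[
H^*(B_0;\Z/p^k)\longrightarrow H^*(M_0;\Z/p^k)
\]
is an isomorphism for $k=1$. By the coefficient exact sequences and the Five Lemma, it is an isomorphism for every $k$.

Choose a finite subcomplex $Q\subseteq B_0$ containing $q(M_0)$. Restriction from $B_0$ to $Q$ is then injective on $H^*(\,\cdot\,;\Z/p^k)$. By naturality of universal coefficients,
\[
\operatorname{Ext}(H_n(W;\Z),\Z/p^k)\longrightarrow\operatorname{Ext}(H_n(Q;\Z),\Z/p^k)
\]
is injective for all $k$. The target has exponent bounded independently of $k$. A copy of the divisible group $\Z/p^\infty$ in $H_n(W;\Z)$ would be a direct summand, and would contribute $\operatorname{Ext}(\Z/p^\infty,\Z/p^k)\cong\Z/p^k$ to the source. This is impossible for large $k$.
\end{proof}

\section{A finite extension with no geometric action}\label{S3}

Homology in this section has integer coefficients.

\begin{lemma}\label{telescope}
There is a contractible flag complex $L$ with a simplicial action of $P\times\langle t\rangle$ such that:
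\begin{enumerate}
\item $\langle t\rangle\cong\Z$ acts freely and cocompactly;
\item no vertex is adjacent to one of its $P$-translates; and
\item the fixed set $K=L^P$ has $H_1(K)\cong\Z[1/p]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Theta$ be the union of $p$ disks $D_1,\dots,D_p$ with a common boundary circle. Let $P$ fix the circle and permute the disks cyclically. We define a $P$-map $f\colon\Theta\to\Theta$ which is $z\mapsto z^p$ on the circle. In $D_1$, collapse the $p$ radii ending at the $p$th roots of unity to a point. The result is a wedge of $p$ disks, which we send onto $D_1,\dots,D_p$. Extend equivariantly.

On cellular chains, $f$ takes every $D_i$ to $D_1+\dots+D_p$. So it is zero on
\[
H_2(\Theta)=\Bigl\{\sum a_iD_i \Bigm| \sum a_i=0\Bigr\}.
\]
Since $\Theta$ is simply connected, the bi-infinite mapping telescope of $f$ is contractible. Its fixed set is the telescope of $z\mapsto z^p$, whose first homology is $\Z[1/p]$.

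The mapping torus of $f$ is a finite $P$-CW complex. Replace it by a $P$-homotopy equivalent finite simplicial $P$-complex, subdivide barycentrically, and let $L$ be the universal cover. Then $L$ is $(P\times\Z)$-homotopy equivalent to the telescope. The subdivision ensures that $L$ is flag and satisfies (2).
\end{proof}

By (2), $K$ is the full subcomplex on the fixed vertices, so it is also flag.

\begin{definition}
Let $J$ be a nonempty flag complex with a free cocompact simplicial action of $\langle t\rangle\cong\Z$, and let $A_J$ be its right-angled Artin group. Define
\[
N_J=\ker\bigl(\varphi\colon A_J\rtimes\langle t\rangle\to\Z\bigr),
\]
where $\varphi$ sends $t$ and every vertex of $J$ to $1$.
\end{definition}

The group $A_J\rtimes\langle t\rangle$ is a graph-wreath product in the sense of \cite{KM}. It is essential below that $\varphi(t)\neq0$.

\begin{lemma}\label{kernel}
If $J$ is contractible, then $N_J$ has Type F. If $H_1(J)\cong\Z[1/p]$, then there is a surjection $H_2(N_J)\to\Z[1/p]$ with finitely generated kernel.
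\end{lemma}

\begin{proof}
For a possibly empty simplex $\sigma$ of $J$, let $\Z^\sigma\leq A_J$ be generated by its vertices. Let $\Delta$ be the order complex of all cosets $g\Z^\sigma$, ordered by inclusion. This is the right-angled building of $A_J$, which is contractible \cite{Dav}. (For infinite $J$, take the union over finite full subcomplexes.) Let $\Phi\subseteq\Delta$ be spanned by the cosets with $\sigma\neq\varnothing$. Then $\Delta$ is obtained from $\Phi$ by attaching a cone on a copy of $J$ for each singleton $\{g\}$.

The group $\Gamma=A_J\rtimes\langle t\rangle$ acts on $\Delta$, with $A_J$ acting by left multiplication and $t$ by conjugation. It is transitive on singletons, and the stabilizer of $\{1\}$ is $\langle t\rangle$. Since $\varphi(t)=1$, the group $N_J$ permutes the cones freely and transitively.

A simplex of $\Phi$ is a chain $g\Z^{\sigma_0}\subset\dots\subset g\Z^{\sigma_k}$ with $\sigma_0\neq\varnothing$, and there are finitely many $\Gamma$-orbits of these. No nontrivial power of $t$ preserves $\sigma_0$, so the stabilizer of the chain is $g\Z^{\sigma_0}g^{-1}$, which fixes it pointwise. This stabilizer maps onto $\Z$ under $\varphi$. Hence $N_J$ also acts rigidly on $\Phi$ with finite quotient, and its stabilizers are finitely generated free abelian groups.

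If $J$ is contractible, then $\Phi\simeq\Delta$ is contractible. A group acting rigidly on a contractible complex, with finite quotient and Type F stabilizers, has Type F \cite[Theorem 7.3.4]{Geo}. This proves the first assertion.

For any $J$, the equivariant homology groups $H_i^{N_J}(\Phi)$ are finitely generated, and $H_2^{N_J}(\Delta,\Phi)\cong H_1(J)$ by excision. So there is an exact sequence
\[
H_2^{N_J}(\Phi)\to H_2(N_J)\to H_1(J)\to H_1^{N_J}(\Phi).
\]
Every homomorphism from $\Z[1/p]$ to a finitely generated abelian group has finite image, and every finite index subgroup of $\Z[1/p]$ is isomorphic to $\Z[1/p]$. Thus, if $H_1(J)\cong\Z[1/p]$, the image of $H_2(N_J)$ is isomorphic to $\Z[1/p]$. The kernel is finitely generated by exactness.
\end{proof}

\begin{lemma}\label{fixed}
For $L$ and $K$ as in Lemma~\ref{telescope}, the fixed subgroup of $P$ in $N_L$ is $N_K$.
\end{lemma}

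\begin{proof}
Since $P$ fixes $t$, it is enough to show that every $P$-fixed $g\in A_L$ lies in $A_K$. Suppose $g\neq1$. The vertices that can occur as the first letter of a reduced word for $g$ form a $P$-invariant set and span a simplex. By Lemma~\ref{telescope}(2), they are all fixed. Cancel one such letter and use induction on length.
\end{proof}

It remains to turn $\Z[1/p]$ into $\Z/p^\infty$. We use the finite Kan--Thurston theorem in the form given by Leary \cite[Theorem A]{Lea}. It assigns to each finite connected simplicial complex $Q$ a finite aspherical complex $T_Q$ and a homology isomorphism $T_Q\to Q$. Inclusions of connected complexes induce $\pi_1$-injective maps.

\begin{proof}[Proof of Theorem~\ref{A}]
Lemma~\ref{kernel} gives a surjection $H_2(N_K)\to\Z[1/p]$ with finitely generated kernel. Choose a finite connected simplicial complex $Q$, mapping to a $K(N_K,1)$, such that the image of $H_2(Q)$ contains this kernel and a preimage of $1$. Let $CQ$ be the cone on $Q$, and put
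\[
S=\pi_1(T_Q),\qquad A=\pi_1(T_{CQ}).
\]
Both groups have Type F, $A$ is acyclic, and there is an injection $\iota\colon S\to A$. There is also a homomorphism $\theta\colon S\to N_K$ induced by $T_Q\to Q$. The group $H_2(N_K)/\theta_*H_2(S)$ is the quotient of $\Z[1/p]$ by a nonzero cyclic subgroup, so it contains $\Z/p^\infty$.

Using the injections $(\theta,\iota)$ and $\iota$, form
\[
N=(N_L\times A)*_S A.
\]
This is an amalgam of Type F groups over a Type F group, so it has Type F. Let $P$ act on $N_L$ as before and trivially on both copies of $A$. Since $\theta(S)\subseteq N_K$, this defines a nontrivial action on $N$ that fixes $S$.

We claim that the fixed subgroup is
\[
W=(N_K\times A)*_S A.
\]
Let $\gamma$ generate $P$, and let $x=x_1\cdots x_k$ be a reduced expression for a fixed element. If $k\leq1$, apply Lemma~\ref{fixed}. Otherwise $\gamma(x_1)\cdots\gamma(x_k)$ is a second reduced expression for $x$, so $\gamma(x_1)=x_1s$ with $s\in S$. Then $x_1=\gamma^p(x_1)=x_1s^p$, and $s=1$ because $S$ is torsion-free. So $x_1$ is fixed, and the claim follows by induction on $k$.

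Since $A$ is acyclic, the Mayer--Vietoris sequence embeds $H_2(N_K)/\theta_*H_2(S)$ in $H_2(W)$. By Proposition~\ref{obstruction}, $N\rtimes P$ has no proper cocompact action on an AR.

Finally, replace $N$ by $N\times\Z$, with $P$ acting trivially on $\Z$. The new group has a weak $\cZ$-structure by \cite{Gui}. Its fixed subgroup $W\times\Z$ retracts onto $W$, so Proposition~\ref{obstruction} still applies.
\end{proof}

\section{$\cZ$-compactifications of $2$-complexes}\label{S4}

In this section and the next, homology is singular with coefficients in $\F_2$. Let $D$ be a finite $2$-dimensional simplicial complex with $T$ triangles, in which every edge lies in at least two triangles. We begin with a combinatorial lemma. Its proof adapts Kneser's finiteness argument, as used for tracks by Dunwoody \cite{Dun}.

\begin{definition}
A \emph{pattern} in $D$ is a piecewise linear graph $\Sigma$ that misses the vertices and meets each triangle in a finite disjoint union of properly embedded arcs and circles. It is equipped with a locally constant \emph{index} $D-\Sigma\to\Z$, whose values on the two sides of each arc or circle differ by exactly $1$.

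The pattern cuts the open triangles into \emph{faces} and the open edges into \emph{segments}. A face of index $j$ is \emph{wide} if it borders faces of both indices $j-1$ and $j+1$. A set of faces is a \emph{relative cycle} if every segment lies on an even number of its members.
\end{definition}

Thus a relative cycle is a mod $2$ chain with boundary in $\Sigma$.

\begin{lemma}\label{pattern}
If the indices at the ends of some edge differ by at least $4T+2$, then some relative cycle contains a wide face.
\end{lemma}

\begin{proof}
We use induction, first on the number of points of $\Sigma$ on edges and then on the number of circles. The indices of the vertices never change.

If some triangle contains a circle, erase an innermost one and give its disk the surrounding index. A relative cycle for the new pattern that contains a wide face gives one for the old pattern, by omitting the disk.

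Next suppose there are no circles, but some arc has both ends on one edge. An innermost such arc, together with a segment $s$, bounds a face $\beta$. Let $j$ be the index of $\beta$ and $j'$ the index across the arc. Change the index to $j'$ on $\beta$ and on a thin neighborhood of $s$ in every other triangle containing $s$. This produces a pattern with two fewer points on edges. The face across the arc absorbs $\beta$. In each of the other triangles, the face at $s$ shrinks, and the faces at the two neighboring segments are joined by a strip.

By induction, the new pattern has a relative cycle containing a wide face. Give each old face other than $\beta$ the coefficient of the new face that it becomes. The parity condition then holds at every segment except possibly $s$. Choose the coefficient of $\beta$ so that it holds there too. A new wide face comes from at least one old wide face. This is clear if the face was unchanged or shrunk. If it was enlarged, each of its old constituents of index $j'$ already bordered index $j$, and one of them borders the other neighboring index. So the old pattern has a relative cycle containing a wide face.

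We may now assume that there are no circles and that every arc joins two different edges. In each triangle, all but at most four faces are then quadrilaterals bounded by two arcs and two segments. Hence there is an index $j$, strictly between those at the ends of the given edge, such that every face of index $j$ is a quadrilateral.

Call a segment of index $j$ \emph{crossing} if its neighbors along its edge have indices $j-1$ and $j+1$. The given edge contains one. A quadrilateral with a crossing side is wide, and its opposite side is crossing. Form the finite graph whose vertices are the crossing segments and whose edges are these quadrilaterals. By the hypothesis on $D$, every vertex has valence at least two. So the graph contains a circuit, and its quadrilaterals form the required relative cycle.
\end{proof}

Now let $X$ be a contractible, locally finite, $2$-dimensional simplicial complex, and let $\overline X$ be any $\cZ$-compactification. For open $U\subseteq\overline X$, the map $H_*(U\cap X)\to H_*(U)$ is injective. Indeed, for small $s$ the homotopy $h_s$ keeps a given chain inside $U$ and pushes it into $X$.

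\begin{lemma}\label{tame}
Let $A\subseteq U\subseteq\overline X$, with $A$ closed and $U$ open. There is a compact $C\subseteq X$ such that
\[
H_2(X,A\cap X)\longrightarrow H_2(X,X-\{x\})
\]
is zero for every $x\in X-(U\cup C)$.
\end{lemma}

\begin{proof}
The ANR $U$ has the homotopy type of a CW complex, and $A$ is compact. So $H_1(A)\to H_1(U)$ has finite-dimensional image. By the injectivity just noted, so does $H_1(A\cap X)\to H_1(U\cap X)$. Since $X$ is contractible, the last map is identified with
\[
H_2(X,A\cap X)\longrightarrow H_2(X,U\cap X).
\]
Take $C$ to contain the supports of finitely many chains whose classes span its image.
\end{proof}

A \emph{copy of $D$} in $X$ is a subcomplex identified with a subdivision of $D$. Its \emph{corners} are the original vertices of $D$. Two corners are \emph{adjacent} if they span an edge of $D$, however far apart they are in $X$.

\begin{proposition}\label{corners}
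For every $\varepsilon>0$ there is a compact $C\subseteq X$ such that, in every copy of $D$ missing $C$, adjacent corners are at $\overline d$-distance less than $\varepsilon$.
\end{proposition}

\begin{proof}
Otherwise there are copies $D_n$, leaving every compact subset of $X$, with adjacent corners $x_n\to z$ and $y_n\to z'\neq z$. Put $m=4T+2$ and $I=\{1,\dots,m\}$. Choose a continuous $f\colon\overline X\to\R$ with $f(z)=-1$ and $f(z')=m+2$. Apply Lemma~\ref{tame} to
\[
A=\{x\mid\operatorname{dist}(f(x),I)\leq0.1\},\qquad
U=\{x\mid\operatorname{dist}(f(x),I)<0.2\}.
\]
Fix $n$ so large that $D_n$ misses the resulting compact set, $f(x_n)<0$, and $f(y_n)>m+1$.

Approximate $f|_{D_n}$ within $0.1$ by a function $f'$ that is linear on a finer subdivision and takes no integer value at its vertices. Then $\Sigma=(f')^{-1}(I)$ is a pattern contained in $A$, where the index of $x$ is the number of $i\in I$ with $i<f'(x)$. The corners $x_n$ and $y_n$ have indices $0$ and $m$.

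By Lemma~\ref{pattern}, some relative cycle $c$ contains a wide face, say of index $j$. On that face $f'$ takes every value in $(j,j+1)$. So the face contains a point $x$, interior to a $2$-simplex of $X$, with $j+0.4<f'(x)<j+0.6$. Then $x\notin U$. But $c$ represents a class in $H_2(X,A\cap X)$ with nonzero image in $H_2(X,X-\{x\})$. This contradicts Lemma~\ref{tame}.
\end{proof}

\section{A Type F group with no coarse $\cZ$-boundary}\label{S5}

Let $D$ be the barycentric subdivision of a triangulation of the dunce hat. It is a contractible flag $2$-complex, and every edge lies in at least two triangles. Let $H$ be the kernel of the homomorphism $A_D\to\Z$ sending every vertex to $1$.

We recall the geometry from \cite{BB}. The universal cover $Y$ of the Salvetti complex of $A_D$ is the union of the flats $g\R^\sigma$, for $g\in A_D$ and simplices $\sigma$ of $D$. The homomorphism extends to a height function $Y\to\R$ that is affine on cubes. Its zero set $X$ is a locally finite $2$-dimensional simplicial complex, on which $H$ acts freely and cocompactly. Since $D$ is contractible, so is $X$. Thus $H\backslash X$ is a finite $2$-dimensional $K(H,1)$.

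If $g\in A_D$ has height $-n<0$, then the simplices
\[
g\cdot\Bigl\{x\in\R^\sigma\Bigm| x_v\geq0,\ \sum_v x_v=n\Bigr\}
\]
fit together to form a copy $D_g$ of $D$ in $X$. It is embedded, as one sees by applying the abelianization map $Y\to\R^{D^{(0)}}$.

\begin{proof}[Proof of Theorem~\ref{B}]
Suppose $H$ has a coarse $\cZ$-structure. By boundary swapping \cite[Theorem 5.2]{GM}, every proper metric AR on which $H$ acts geometrically then has a controlled $\cZ$-compactification. Let $\overline X$ be one for $X$, with its path metric.

Fix a triangle $\sigma$ of $D$, identify $\R^\sigma$ with $\R^3$, and consider the plane
\[
V=X\cap\R^\sigma=\{x_1+x_2+x_3=0\}.
\]
The vertices of a barycentric subdivision are colored by dimension, and this gives a simplicial retraction $D\to\sigma$. It induces a height-preserving retraction $Y\to\R^\sigma$, which restricts to $\pi\colon X\to V$. For $g\in\Z^3$ of negative height,
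\[
\pi(D_g)=\{x\in V\mid x_i\geq g_i\text{ for }i=1,2,3\}.
\]
The three vertices of this triangle are mutually adjacent corners of $D_g$.

For an integer $R>0$, let $\lambda_R$ be the boundary of the triangle
\[
\{x\in V\mid x_i\leq R\text{ for }i=1,2,3\}.
\]
We claim that $\operatorname{diam}_{\overline d}\lambda_R\to0$ as $R\to\infty$.

Given $\varepsilon>0$, take $C$ from Proposition~\ref{corners}, and let $R$ exceed all coordinates of points of $\pi(C)$. Let $x$ and $y$ be distinct lattice points on one side of $\lambda_R$, say the side $x_1=R$. They are adjacent corners of $D_g$ for
\[
g=(R,\min\{x_2,y_2\},\min\{x_3,y_3\}).
\]
The first coordinate is at least $R$ on $\pi(D_g)$, so $D_g$ misses $C$. Therefore $\overline d(x,y)<\varepsilon$. Any two sides of $\lambda_R$ share a lattice point, so all lattice points of $\lambda_R$ are within $2\varepsilon$ of one another. Because the compactification is controlled, the edges of $X$ in $\lambda_R$ have $\overline d$-diameter less than $\varepsilon$ for large $R$. The claim follows.

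A subsequence of the loops $\lambda_R$ therefore converges to a single point $z\in\overline X-X$. Fix a point $o\in V$ interior to a $2$-simplex of $X$. Since $\overline X$ is locally contractible at $z$, some $\lambda_R$ enclosing $o$ is null-homotopic in $\overline X-\{o\}$. It is then null-homologous in $X-\{o\}$. But the triangle that it bounds generates
\[
H_2(X,X-\{o\})\cong H_1(X-\{o\})\cong\F_2,
\]
a contradiction. The last assertion of the theorem follows from \cite[Theorem 0.1]{GM}.
\end{proof}

\section{A finite extension of a CAT(0) group}\label{S6}

The example uses a sheared product action of the kind studied by Bowers and Ruane \cite{BR}. Let $F_a=\langle a,a'\rangle$ and $F_b=\langle b,b'\rangle$ be free of rank two. Let $E=\langle a,b\rangle\rtimes\Z/3$, where $\langle a,b\rangle\cong\Z^2$ and the generator of $\Z/3$ acts by $a\mapsto b\mapsto(ab)^{-1}$. With $\langle z\rangle\cong\Z$, put
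\[
\Lambda=(F_a\times F_b\times\langle z\rangle)*_{\langle a,b\rangle}E.
\]
Let $r$ be the involution of $\Lambda$ that inverts $z$ and fixes $F_a$, $F_b$ and $E$ pointwise.

\begin{proof}[Proof of Theorem~\ref{C}]
We show that $\Lambda$ is CAT(0) and that $G=\Lambda\rtimes\langle r\rangle$ is not.

Let $F_a\times F_b\times\langle z\rangle$ act on the product of the two Cayley trees and $\R$. The action on the trees is the standard one. On $\R$, let $a$ and $z$ translate by $1$, let $b$ translate by $-1$, and let $a',b'$ act trivially. This action is geometric. On the product of $\R$ with their axes in the trees, $a$ and $b$ translate by $(1,0,1)$ and $(0,1,-1)$. These vectors have equal length and make an angle of $2\pi/3$. So $\langle a,b\rangle$ preserves a flat plane, on which its action extends to a geometric action of $E$. The equivariant gluing theorem \cite[II.11.18]{BH} shows that $\Lambda$ is CAT(0).

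The group $G$ acts on the Bass--Serre tree of $\Lambda$ with abelian edge stabilizers. So $F_a$ fixes exactly one vertex, whose stabilizer is $F_a\times F_b\times\langle z,r\rangle$. It follows that the centralizer of $\{a,a',r\}$ in $G$ is $F_b\times\langle r\rangle$.

Suppose $G$ acts geometrically on a proper CAT(0) space $X$. By \cite[II.6.8]{BH}, $\operatorname{Min}(a)$ splits as $X'\times\R$. The element $a$ acts trivially on $X'$, and $F_b$ preserves the splitting and translates $\R$ through a homomorphism $\psi\colon F_b\to\R$. For large $R$, the set
\[
C=\{x\in\operatorname{Min}(a)\mid d(x,a'x)\leq R,\ d(x,rx)\leq R\}
\]
is nonempty, closed, convex and $F_b$-invariant.

The usual centralizer argument shows that $F_b$ acts cocompactly on $C$. Let $Q$ be a compact set whose $G$-translates cover $X$. If $gQ$ meets $C$, then properness leaves only finitely many possibilities for $(g^{-1}ag,\,g^{-1}a'g,\,g^{-1}rg)$. So $g$ lies in one of finitely many right cosets of $F_b\times\langle r\rangle$.

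Thus $C$ is Gromov hyperbolic, and the orbit map of a point $x\in C$ is a quasi-isometry $F_b\to C$. By stability of quasi-geodesics, the geodesic from $b^nx$ to $b'b^nx$ passes uniformly close to $x$. Both endpoints have $\R$-coordinate $n\psi(b)+O(1)$, and hence so does every point of this geodesic. Therefore $\psi(b)=0$. The translation lengths then satisfy $|ab|^2=|a|^2+|b|^2>|a|^2$. This is impossible, since $ab$ is conjugate to $a^{-1}$ in $E$.
\end{proof}

\section{Open questions}

The quasi-isometry invariance of classical $\cZ$-structures, of $E\cZ$-structures, and of coarse $E\cZ$-structures remains open. By Theorem~\ref{A}, a proof of either of the first two would have to use the controlled compactification in order to produce an action at all. In the other direction, we ask:

\begin{question}
For $N$ as in the proof of Theorem~\ref{A}, is there a Type F group $B$ such that $N\times B$ admits a $\cZ$-structure?
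\end{question}

Proposition~\ref{obstruction} applies to every such product. So a positive answer would show that $\cZ$-structures do not pass to finite extensions, settling \cite[Question A]{GM}.

The proof of Theorem~\ref{B} uses both the dimension of $X$ and the control on its compactification. This leaves:

\begin{question}
Does the group $H$ of Theorem~\ref{B} admit a weak $\cZ$-structure? Does $H\times\Z^k$ admit a $\cZ$-structure for some $k$?
\end{question}

\begin{thebibliography}{GM19}
\bibitem[AHV]{AHV} N. Andrew, S. Hughes and M. Valiunas, \emph{Outer automorphisms of HNN extensions of abelian groups}, arXiv:2610.28750.
\bibitem[Bes]{Bes} M. Bestvina, \emph{Local homology properties of boundaries of groups}, Michigan Math. J. \textbf{43} (1996).
\bibitem[BB]{BB} M. Bestvina and N. Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. \textbf{129} (1997).
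\bibitem[BR]{BR} P. Bowers and K. Ruane, \emph{Boundaries of nonpositively curved groups of the form $G\times\Z^n$}, Glasgow Math. J. \textbf{38} (1996).
\bibitem[BH]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem[Bro]{Bro} K. Brown, \emph{Cohomology of groups}, Springer, 1982.
\bibitem[Dav]{Dav} M. Davis, \emph{Buildings are CAT(0)}, in Geometry and cohomology in group theory, London Math. Soc. Lecture Note Ser. \textbf{252}, 1998.
\bibitem[DZ]{DZ} R. Decker and M. Zaremsky, \emph{Vietoris--Rips complexes of affine Coxeter groups}, arXiv:2610.38703.
\bibitem[Dun]{Dun} M. Dunwoody, \emph{The accessibility of finitely presented groups}, Invent. Math. \textbf{81} (1985).
\bibitem[FL]{FL} F. T. Farrell and J.-F. Lafont, \emph{EZ-structures and topological applications}, Comment. Math. Helv. \textbf{80} (2005).
\bibitem[Geo]{Geo} R. Geoghegan, \emph{Topological methods in group theory}, Springer, 2008.
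\bibitem[Gui]{Gui} C. Guilbault, \emph{Weak $\cZ$-structures for some classes of groups}, Algebr. Geom. Topol. \textbf{14} (2014).
\bibitem[GM19]{GM19} C. Guilbault and M. Moran, \emph{Proper homotopy types and $\cZ$-boundaries of spaces admitting geometric group actions}, Expo. Math. \textbf{37} (2019).
\bibitem[GM]{GM} C. Guilbault and M. Moran, \emph{Coarse $\cZ$-boundaries for groups}, arXiv:2010.08064.
\bibitem[KM]{KM} P. Kropholler and A. Martino, \emph{Graph-wreath products and finiteness conditions}, J. Pure Appl. Algebra \textbf{220} (2016).
\bibitem[Lea]{Lea} I. Leary, \emph{A metric Kan--Thurston theorem}, J. Topol. \textbf{6} (2013).
\bibitem[LN]{LN} I. Leary and B. Nucinkis, \emph{Some groups of type VF}, Invent. Math. \textbf{151} (2003).
\bibitem[Qui]{Qui} D. Quillen, \emph{The spectrum of an equivariant cohomology ring I}, Ann. of Math. \textbf{94} (1971).
\end{thebibliography}
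\end{document}
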